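# THE HASSE PRINCIPLE FOR THREE QUADRATIC FORMS IN FOURTEEN VARIABLES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth intersection of three quadrics in at least 14 variables over a number field satisfies the Hasse principle and weak approximation. The previous bound, due to Heath-Brown, was 19. The proof first constructs a conic on the variety, and then finds a rational point on a conic bundle surface containing it.

## 1. Introduction

Let $X \subset \mathbb P^{n-1}$ be a smooth complete intersection of $r$ quadrics over a number field $k$. If $\dim X \ge 3$, there is no Brauer–Manin obstruction. If moreover $n > 2r$, then $X$ is a Fano variety, and Colliot-Thélène's conjecture on rationally connected varieties predicts that $X$ satisfies the Hasse principle.

For $r = 1$ this is the theorem of Hasse and Minkowski. For $r = 2$ it was proved by Colliot-Thélène, Sansuc and Swinnerton-Dyer [6] when $n \ge 9$, and by Heath-Brown [16] when $n = 8$. Much less is known for $r = 3$. The circle method (Birch [2], Skinner [21]) applies when $n \ge 27$, and the best bound known to us is $n \ge 19$, obtained by Heath-Brown [15]. The difficulty lies in finding a first rational point; once there is one, weak approximation is known in fewer variables (see Skorobogatov [22]).

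We prove the conjecture for $r = 3$ and all $n \ge 14$, over every number field. The cases $7 \le n \le 13$ are not settled here.

**Notation.** Let $V$ be a vector space of dimension $n$ over a field of characteristic $\neq 2$. For a quadratic form $Q$ on $V$, we write $Q(x,y)$ for the symmetric bilinear form with $Q(x,x) = Q(x)$. A nonzero vector and the corresponding point of $\mathbb P(V)$ are denoted by the same letter. A *pencil* is a vector space of quadratic forms of dimension 2, and a *net* is one of dimension 3. For a space $\mathcal S$ of forms and a subspace $U \subseteq V$, put

$$U^{\mathcal S} = \{y \in V : Q(u,y) = 0 \text{ for all } u \in U,\ Q \in \mathcal S\}.$$

We call $\mathcal S$ *smooth* if, over the algebraic closure, $Q(x,\cdot) \ne 0$ for every nonzero member $Q$ and every common zero $x \neq 0$ of $\mathcal S$. Its zero locus is then a smooth complete intersection. If this locus has positive dimension, it is geometrically irreducible and lies on no hyperplane, and the only quadrics containing it are those of $\mathcal S$. A pencil is smooth if and only if its determinant, a binary form of degree $n$, has $n$ distinct roots (see [19]).

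Two inequalities will be used repeatedly. For every subspace $H \subseteq V$,

$$\operatorname{rank} Q|_H \ \ge\ \operatorname{rank} Q - 2\operatorname{codim} H. \tag{1}$$

If $Q$ is a nonzero member of a smooth space $\mathcal S$ of dimension $r$, then

$$\operatorname{rank} Q \ \ge\ n - r + 1, \tag{2}$$

since a radical of dimension $r$ would contain a geometric common zero of the remaining $r-1$ forms.

Heath-Brown [15] finds a $\mathbb P^7$ on one of the three quadrics and applies his theorem on pairs of forms to the other two. We instead find a plane on two of the quadrics. The third then cuts out a conic $C \subset X$, which we can make solvable at all places of bad reduction. The conic need not have a rational point, but it lies on many surfaces in $X$ that are fibred into conics with at most four degenerate fibres. On these surfaces, the only obstruction to the Hasse principle comes from the reciprocity law. The idea of exploiting a conic in this way is due to Salberger, who used it for two quadrics (see [5] and [10]).

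Section 3 deals with the completions of $k$, and Section 4 with the global construction. The main result is Theorem 15.

## 2. Preliminaries

This section contains the theorems that we quote, together with four lemmas. From now on, $k$ is a number field.

**2.1. Pairs of quadratic forms.** The first result is due to Colliot-Thélène, Sansuc and Swinnerton-Dyer [6] for $m \ge 9$, and to Heath-Brown [16] for $m = 8$.

**Theorem 1.** *The zero locus of a smooth pencil in $m \ge 8$ variables over $k$ satisfies the Hasse principle and weak approximation.*

Let $\mathcal P$ be a smooth pencil in $m$ variables with zero locus $Y$, and let $y \in Y$. Then $\mathcal P$ induces a pair of forms on the space $\langle y\rangle^{\mathcal P}/\langle y\rangle$, which has dimension $m-3$. Their zero locus $Y_y$ parametrizes the lines on $Y$ through $y$. We call $y$ *regular* if the induced pair spans a smooth pencil. This is a Zariski open condition.

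**Lemma 2.** *Assume that the characteristic is $0$ and that $m \ge 6$. Then the regular points are dense in $Y$. They are also dense in every smooth, geometrically irreducible divisor $D \subset Y$ that lies on no hyperplane.*

*Proof.* Over the algebraic closure, we may assume that $\mathcal P$ is spanned by $Q_1 = \sum x_i^2$ and $Q_2 = \sum a_i x_i^2$ with distinct $a_i$. For $y \in Y$, put

$$G_y(t) = \prod_j (t-a_j) \cdot \sum_i \frac{y_i^2}{t-a_i}.$$

Since $Q_1(y) = Q_2(y) = 0$, this polynomial has degree at most $m-3$, and the coefficient of $t^{m-3}$ is $\sum a_i^2y_i^2$. We regard it as a binary form of degree $m-3$. By Lagrange interpolation, the map $\pi: Y \to \mathbb P^{m-3}$, $y \mapsto G_y$, is the squaring of coordinates followed by a linear isomorphism. It is therefore finite and surjective. It is étale where all $y_i \neq 0$, that is, where no $a_i$ is a root of $G_y$.

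Let $Q, Q'$ be a basis of $\mathcal P$ with $Q$ nondegenerate, and define $z$ by $Q(z,\cdot) = Q'(y,\cdot)$. Then $\langle y\rangle^{\mathcal P}$ is the $Q$-orthogonal complement of the plane $\langle y,z\rangle$, so $Q$ has the same radical on these two subspaces. As $Q(y) = Q(y,z) = 0$, the form induced by $Q$ on $\langle y\rangle^{\mathcal P}/\langle y\rangle$ is degenerate exactly when $Q(z) = 0$.

For $(Q,Q') = (tQ_1-Q_2,\,Q_1)$ we find $Q(z) = \sum y_i^2/(t-a_i)$. For $(Q,Q') = (Q_1,Q_2)$ we find $Q(z) = \sum a_i^2y_i^2$. Hence, if all $y_i \ne 0$ and $G_y$ has $m-3$ distinct roots, the determinant of the induced pair is nonzero and has $m-3$ distinct roots. Such a point $y$ is regular, which proves the first claim.

Now suppose that $D$ contains no regular point. Since $D$ lies on no coordinate hyperplane, $\pi(D)$ is contained in the discriminant hypersurface $\Sigma \subset \mathbb P^{m-3}$. As $\pi$ is finite and $\Sigma$ is irreducible, we have $\pi(D) = \Sigma$.

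Choose $G \in \Sigma$ with one triple root and otherwise simple roots, none of them among the $a_i$. Analytically near $G$, the hypersurface $\Sigma$ is the product of a cuspidal curve and a smooth variety, so its germ is irreducible and singular. But $\pi$ is étale at any point of $D$ above $G$, and it maps the germ of $D$ there onto a smooth hypersurface germ contained in $\Sigma$. This is a contradiction. □

To find linear spaces over local fields, we use Amer's theorem [1]: two forms $Q_1, Q_2$ over a field $F$ vanish on a common subspace of dimension $d$ if and only if $Q_1 + tQ_2$ vanishes on a subspace of dimension $d$ over $F(t)$. We combine it with the following facts.

- If $F$ is a finite extension of $\mathbb Q_p$, every quadratic form in at least 9 variables over $F(t)$ is isotropic (Parimala and Suresh [18] for odd $p$, Leep [17] for all $p$).
- A nondegenerate form in at least 3 variables over $\mathbb R(t)$ is isotropic if it is indefinite at every ordering (Witt [23]).

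The first of these was used in the same way by Heath-Brown [14].

**Lemma 3.** *Let $F$ be a local field of characteristic $0$, and let $Y$ be the zero locus of a smooth pencil in $m \ge 11$ variables over $F$. If $F = \mathbb R$, assume that every nonzero member has at least two positive and two negative eigenvalues. Then the points of $Y(F)$ that lie on a line of $Y$ defined over $F$ are Zariski dense in $Y$.*

*Proof.* We first show that $Y$ contains a line over $F$. This is clear for $F = \mathbb C$. In the other cases, the facts above allow us to split off two hyperbolic planes from $Q_1+tQ_2$. For $F = \mathbb R$, note that the signature at any ordering of $\mathbb R(t)$ is that of a suitable real specialization. Amer's theorem now gives the line.

The normal bundle of a line in $Y$ has rank $m-4$ and degree $m-6$, and it is a subbundle of $\mathcal O(1)^{m-2}$. All its summands therefore have degree $\ge -1$, so its $H^1$ vanishes and the scheme of lines on $Y$ is smooth. This scheme is geometrically connected by [7, Théorème 2.1].

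The variety of pairs consisting of a line on $Y$ and a point on it is thus smooth and geometrically irreducible. It has an $F$-point, so its $F$-points are Zariski dense. Since it maps onto $Y$, the lemma follows. □

**2.2. Finite fields.** A common zero of several forms is called *nonsingular* if their gradients there are linearly independent.

**Lemma 4.** *Let $f_1,\dots,f_r$ be quadratic forms in $m$ variables over $\mathbb F_q$, where $q$ is odd. For $\lambda \in \mathbb P^{r-1}(\mathbb F_q)$, let $\rho(\lambda)$ be the rank of $\sum \lambda_if_i$. If*

$$\sum_{\lambda} \left( (q-1)\,q^{-\rho(\lambda)/2} + q^{\,r-\rho(\lambda)} \right) < 1, \tag{3}$$

*then the forms have a nonsingular common zero in $\mathbb F_q^m$.*

*Proof.* The Gauss sum of a form of rank $\rho$ has absolute value $q^{m-\rho/2}$. By orthogonality of characters, the number of common zeros is at least

$$q^{m-r}\Big(1 - (q-1)\sum_\lambda q^{-\rho(\lambda)/2}\Big).$$

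A singular zero lies in the radical of some $\sum\lambda_if_i$, so there are at most $\sum_\lambda q^{m-\rho(\lambda)}$ singular zeros. By (3), the first number exceeds the second. □

**2.3. Fibrations.** Let $W$ be a geometrically integral variety over $k$ with smooth projective model $W^c$. We call $W$ rationally connected if $W^c$ is geometrically so. Such a $W$ *has property* (BM) if $W^c(k)$ is dense in the Brauer–Manin set of $W^c$. This does not depend on the choice of model.

If $W$ is smooth, has (BM), and $\operatorname{Br} k \to \operatorname{Br} W^c$ is onto, then by the reciprocity law $W$ satisfies the Hasse principle and weak approximation.

The next theorem combines results of Colliot-Thélène, Sansuc and Swinnerton-Dyer [6], Salberger [20] and Colliot-Thélène [3].

**Theorem 5.** *A conic bundle surface over $\mathbb P^1_k$ with at most four degenerate geometric fibres has property* (BM).

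A scheme over a field is *split* if it has a nonempty geometrically integral open subscheme. The following theorem is due to Harari [10, 11]. We state it in the form that results from [9]; see also [12, §9].

**Theorem 6.** *Let $W$ be smooth, projective and geometrically integral over $k$, and let $W \to \mathbb P^1_k$ be a dominant morphism with rationally connected generic fibre. Assume that all closed fibres are split, and that the fibres over all but finitely many $k$-points have* (BM). *Then $W$ has* (BM).

In our application the base has higher dimension, and the splitting of fibres will come from a constant subvariety.

**Lemma 7.** *Let $W$ be smooth and geometrically integral over $k$, and let $f: W \to B$ be a dominant morphism to a $k$-rational variety. Assume that*

1. *the generic fibre is geometrically integral and rationally connected;*
2. *the fibres over the $k$-points of some dense open subset of $B$ have* (BM);
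3. *there are a geometrically integral $k$-variety $\Gamma$ and a rational map $\sigma: B\times\Gamma \dashrightarrow W$ such that $f\circ\sigma$ is the projection to $B$.*

*Then $W$ has* (BM).

*Proof.* We use induction on $d = \dim B$, the case $d = 0$ being trivial. We may assume that $B$ is open in $\mathbb A^d$. Let $g$ be the first coordinate of $f$, and choose the model $W^c$ so that $g$ extends to a morphism $W^c \to \mathbb P^1$.

The generic fibre of $g$ is rationally connected by [9]. For all but finitely many $a \in k$, the restriction of $f$ to $g^{-1}(a)$ satisfies the three assumptions over a base of dimension $d-1$. These fibres therefore have (BM).

Let $K$ be the function field of $\mathbb A^{d-1}\times\Gamma$. The map $\sigma$ defines a rational section of $W^c_K \to \mathbb P^1_K$, which extends to a section by properness. Since $W^c$ is smooth, the morphism is smooth along this section.

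For every closed point $p \in \mathbb P^1_k$, the smooth locus of the fibre over $p$ thus has a point over $K \otimes_k k(p)$. This is a field in which $k(p)$ is algebraically closed. The component of the smooth locus containing that point is therefore geometrically integral, so the fibre is split. Now apply Theorem 6. □

Finally, we need a result of Colliot-Thélène [4], who attributes it to Salberger.

**Theorem 8.** *Let $W \subset \mathbb P^N_k$ be a geometrically integral complete intersection of dimension at least $3$, whose singular locus is empty or has codimension at least $4$ in $W$. Then $\operatorname{Br} k \to \operatorname{Br} W^c$ is onto.*

## 3. The Local Problem

Throughout Sections 3 and 4, $\mathcal N$ is a smooth net on $V = k^n$ with $n \ge 14$, and $X$ is its zero locus. For every place $v$ we are given a nonempty open set $\Omega_v \subseteq X(k_v)$, with $\Omega_v = X(k_v)$ for almost all $v$. We want a point of $X(k)$ that lies in every $\Omega_v$.

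The first step is to select two of the three quadrics. Only the real places impose a condition.

**Proposition 9.** *After shrinking $\Omega_v$ at the real places, there is a smooth pencil $\mathcal P \subset \mathcal N$ over $k$ with the following property: for every real $v$ and every $y \in \Omega_v$, each nonzero member of $\mathcal P\otimes k_v$ has at least two positive and two negative eigenvalues on $\langle y\rangle^{\mathcal N}$.*

*Proof.* Fix a real place $v$ and a point $y \in \Omega_v$, and put $T = \langle y\rangle^{\mathcal N}$. This subspace has codimension 3. By (1) and (2), every nonzero member of $\mathcal N\otimes k_v$ has rank at least $n-8 \ge 6$ on $T$.

Choose a norm on $\mathcal N\otimes k_v \cong \mathbb R^3$. Let $K$ be the set of members of norm 1 that have at most one negative eigenvalue on $T$. This set is compact, and we claim that its convex hull does not contain $0$.

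Otherwise, Carathéodory's theorem gives a relation $c_1R_1 + \dots + c_jR_j = 0$ with $R_i \in K$, $c_i > 0$ and $j \le 4$. Each $R_i$ is positive semidefinite on a hyperplane of $T$. Hence $-R_1$ is positive semidefinite on a subspace of codimension at most 3 in $T$. So $R_1|_T$ has at most three positive eigenvalues and at most one negative eigenvalue. This contradicts the bound on its rank.

It follows that the nonzero linear forms $\varphi$ on $\mathcal N\otimes k_v$ that are positive on $K$ form a nonempty open set. The kernel of such a $\varphi$ meets neither $K$ nor $-K$, so it has the required property at $y$. By compactness of its unit circle, it also has this property at all nearby points.

For $\varphi$ in a dense Zariski open subset of $\mathcal N^*$, the pencil $\ker\varphi$ is smooth. Indeed, its zero locus is smooth along $X$ because $\mathcal N$ is smooth. Away from $X$, it is a general fibre of the evaluation morphism $\mathbb P(V)\setminus X \to \mathbb P(\mathcal N^*)$. By weak approximation, some $\varphi \in \mathcal N^*$ meets all these conditions, and we put $\mathcal P = \ker\varphi$. □

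Fix this pencil, let $Y$ be its zero locus, and choose a basis $Q_1,Q_2,Q_3$ of $\mathcal N$ with $Q_1,Q_2 \in \mathcal P$.

Let $y,y' \in V\otimes k_v$ be independent vectors such that $\mathcal P$ vanishes on $\langle y,y'\rangle$. We call the pair $(y,y')$ *admissible at $v$* if

- (a) $y$ is a regular point of $Y$, and $y'$ is a regular point of $Y_y$;
- (b) the variety $(Y_y)_{y'}$ has a $k_v$-point;
- (c) the restriction of $Q_3$ to $\langle y,y'\rangle$ is nondegenerate and has a zero in $\Omega_v$.

These conditions depend only on the points $y \in Y(k_v)$ and $y' \in Y_y(k_v)$.

**Proposition 10.** *For every place $v$, the points $y$ that occur as the first member of an admissible pair form a nonempty open subset of $Y(k_v)$. For each such $y$, the points $y'$ for which $(y,y')$ is admissible form an open subset of $Y_y(k_v)$.*

*Proof.* The set $\Omega_v$ is Zariski dense in $X$. By Lemma 2 with $D = X$, it contains a regular point $y$ of $Y$. Then $Y_y$ is the zero locus of a smooth pencil in $n-3 \ge 11$ variables. If $v$ is real, this pencil satisfies the hypothesis of Lemma 3, by Proposition 9 and the inclusion $\langle y\rangle^{\mathcal N} \subset \langle y\rangle^{\mathcal P}$.

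Since $y \in X$ and $\mathcal N$ is smooth, $Q_3(y,\cdot)$ induces a nonzero linear form on $\langle y\rangle^{\mathcal P}/\langle y\rangle$. By Lemmas 2 and 3, there is a regular point $y' \in Y_y(k_v)$ with $Q_3(y,y') \ne 0$ that lies on a line of $Y_y$ defined over $k_v$. This gives (a) and (b). Condition (c) holds because $Q_3(y) = 0$ and $Q_3(y,y') \neq 0$.

Near an admissible pair, the subspaces $\langle y\rangle^{\mathcal P}$ and $\langle y,y'\rangle^{\mathcal P}$ have codimensions 2 and 4, and so they vary continuously. Smoothness of a pencil is preserved under small perturbations. So are nonsingular zeros, by the implicit function theorem. Conditions (a), (b) and (c) are therefore open among the pairs on whose span $\mathcal P$ vanishes.

Finally, $y'$ is a nonsingular point of $Y_y$. Every sufficiently small displacement of $y$ in $Y(k_v)$ can thus be followed by a small displacement of $y'$. This proves both claims about openness. □

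Let $S$ be a finite set of places containing the archimedean ones, and large enough that every $v \notin S$ has the following properties:

- $\Omega_v = X(k_v)$;
- the residue field has odd order $q \ge 4n$;
- the $Q_i$ are integral at $v$, and the reductions of $(Q_1,Q_2)$ and $(Q_1,Q_2,Q_3)$ span a smooth pencil and a smooth net.

The next lemma holds for all subspaces at once. This is why $S$ will not have to be enlarged as the global construction proceeds.

**Lemma 11.** *Let $v \notin S$.*

1. *If $\mathcal P$ vanishes on a subspace $U \subset V\otimes k_v$ of dimension at most $2$, then $\mathcal P$ has a common zero in $U^{\mathcal P}$ that does not lie in $U$.*
2. *If $M \subset V\otimes k_v$ has codimension $3$, then the restrictions of $Q_1,Q_2,Q_3$ to $M$ have a nonsingular common zero.*

*Proof.* If a subspace of $V \otimes k_v$ has codimension $c$, its intersection with $\mathcal O_v^n$ reduces to a subspace of codimension $c$ in $\mathbb F_q^n$. We apply Lemma 4 on this reduction, and lift the resulting zero by Hensel's lemma.

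In the first case $c \le 4$. By (1) and (2), all ranks are at least $n-9 \ge 5$. The sum in (3) is then less than $q^{-1/2} + (q+1)q^{-3} < 1$. We obtain a nonsingular zero of the forms restricted to $U^{\mathcal P}$. It cannot lie in $U$, where their gradients vanish.

In the second case $c = 3$. The determinant of the reduced net is not identically zero, since the reduced pencil is smooth. It therefore vanishes at no more than $n(q+1)$ points $\lambda$. At these points $\rho(\lambda) \ge n-8 \ge 6$, and at all others $\rho(\lambda) \ge n-6 \ge 8$. The sum in (3) is at most

$$(q^2+q+1)(q^{-3}+q^{-5}) + n(q+1)(q^{-2}+q^{-3}),$$

which is less than 1 for $q \ge 4n$. □

## 4. The Global Problem

**4.1. Finding a conic.** We construct a plane on $Y$ by applying Theorem 1 three times.

**Proposition 12.** *There is a subspace $\Pi \subset V$ of dimension $3$ such that*

1. *$\mathcal P$ vanishes on $\Pi$, and $\Pi^{\mathcal P}$ has codimension $6$;*
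2. *$C = X \cap \mathbb P(\Pi)$ is a smooth conic;*
3. *$C(k_v)$ meets $\Omega_v$ for every $v \in S$.*

*Proof.* The variety $Y$ contains $X$, so it has points everywhere locally. By Theorem 1 and Proposition 10, there is a $y \in Y(k)$ that is the first member of an admissible pair at every $v \in S$. In particular, $y$ is regular.

The variety $Y_y$ has points at the places in $S$. It has points at the other places by Lemma 11(1). Theorem 1 and Proposition 10 therefore give a $y' \in Y_y(k)$ such that $(y,y')$ is admissible at every $v \in S$.

Now $Z = (Y_y)_{y'}$ is the zero locus of a smooth pencil in $n-6 \ge 8$ variables. It has points at the places in $S$ by (b), and at the other places by Lemma 11(1). By Theorem 1, the set $Z(k)$ is Zariski dense in $Z$.

Put $U = \langle y,y'\rangle$. The form $Q_3$ is nondegenerate on $U$ by (c). We can thus write $U^{\mathcal P} = U\oplus H$ with $H$ orthogonal to $U$ for $Q_3$, and regard $Z$ as a subvariety of $\mathbb P(H)$.

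Suppose that $Q_3$ vanished on $Z$. Then some form $Q_3-aQ_1-bQ_2$ would vanish on $H$, and it would have rank 2 on $U^{\mathcal P}$. But by (1) and (2), its rank there is at least $n-10 \ge 4$. Hence there is a $y'' \in Z(k)$ with $Q_3(y'') \ne 0$.

Let $\Pi = \langle y,y',y''\rangle$. The pencil vanishes on $\Pi$, and $Q_3$ is nondegenerate on it. The smoothness of $Y$ at $y$, of $Y_y$ at $y'$ and of $Z$ at $y''$ shows that each of the three vectors imposes two new linear conditions in the definition of $\Pi^{\mathcal P}$. This proves the first two claims, and the third follows from (c). □

**4.2. From a conic to a point.** Nothing proved so far depends on the basis of $\mathcal P$. We now change this basis so that $Q_1$ is nondegenerate and has Witt index at least 5.

To see that this is possible, let $v$ be real. As one passes from a nondegenerate member of $\mathcal P\otimes k_v$ to its negative, the signature changes by $\pm2$ at each root of the determinant. Some nonempty open set of members therefore has signature $0$ or $\pm1$. By weak approximation, we may choose a nondegenerate $Q_1$ in these sets at all real places. At a finite place, its Witt index is at least $(n-4)/2 \ge 5$. The Hasse–Minkowski theorem then gives the same bound over $k$.

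Let $M$ be the $Q_1$-orthogonal complement of $\Pi$. It contains $\Pi$ and has codimension 3 in $V$. Put

$$X' = X\cap\mathbb P(M).$$

**Lemma 13.** *The variety $X'$ is a geometrically integral complete intersection of dimension $n-7$, and its singular locus has dimension at most $2$. The Brauer group of a smooth projective model of $X'$ consists of constant classes.*

*Proof.* We use the standard argument for the finiteness of the Gauss map of a complete intersection (compare [8]). Since $\mathcal N$ is smooth,

$$X\times\mathbb P(\mathcal N) \longrightarrow \mathbb P(V^*), \qquad (x,Q)\longmapsto Q(x,\cdot)$$

is a morphism. It is finite, because it pulls $\mathcal O(1)$ back to the ample bundle $\mathcal O(1,1)$.

The Jacobian criterion for $X' \subset \mathbb P(M)$ fails at $x$ exactly when $Q(x,\cdot)$ vanishes on $M$ for some $Q \ne 0$. The linear forms vanishing on $M$ make up a plane in $\mathbb P(V^*)$. The criterion therefore fails on a set of dimension at most 2.

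Every component of $X'$ has dimension at least $n-7 \ge 7$. So $X'$ is a complete intersection of dimension $n-7$, with singular locus of codimension at least 5. It is geometrically normal and connected, hence geometrically integral. The last claim follows from Theorem 8. □

We next exhibit a conic bundle structure on $X'$. Write $M = \Pi\oplus E$, where $E$ is orthogonal to $\Pi$ for $Q_3$. Then $\dim E = n-6 \ge 8$, and $Q_1|_E$ is nondegenerate of Witt index at least 2. Let $R \subset \mathbb P(E)$ be the quadric that it defines.

For $w \in E$, let $L_w \in \Pi^*$ be the linear form $x \mapsto 2Q_2(x,w)$. The map $w \mapsto L_w$ is onto $\Pi^*$, because $\Pi^{\mathcal P}$ has codimension 3 in $M$. For $x \in \Pi$ and a scalar $z$, we have

$$\begin{aligned} Q_1(x+zw) &= z^2Q_1(w),\\ Q_2(x+zw) &= z\,\big(L_w(x)+zQ_2(w)\big),\\ Q_3(x+zw) &= Q_3(x)+z^2Q_3(w).\end{aligned}$$

Projection from $\mathbb P(\Pi)$ thus defines a morphism $X'\setminus\mathbb P(\Pi) \to R$. Its fibre over $w$ is the open part $z \neq 0$ of

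$$C_w:\quad L_w(x)+zQ_2(w) = 0,\qquad Q_3(x)+z^2Q_3(w) = 0, \tag{4}$$

a subscheme of the projective 3-space $\mathbb P(\Pi\oplus\langle w\rangle)$.

Let $Q_3^*$ be the form on $\Pi^*$ whose Gram matrix is inverse to that of $Q_3|_\Pi$, and put

$$A(w) = Q_3^*(L_w), \qquad \Delta(w) = A(w)\,Q_3(w)+Q_2(w)^2.$$

Evaluating the adjugate of the quadratic form in (4) at the linear form in (4) gives $\det(Q_3|_\Pi)\,\Delta(w)$. Hence $C_w$ is a smooth conic if and only if $\Delta(w) \ne 0$. The essential point is that $\Delta$ has degree 4.

We claim that $\Delta$ does not vanish identically on $R$. The form $A$ has rank 3, so it does not vanish on $R$. When $A(w) \ne 0$, the line $L_w = 0$ meets $C$ in two distinct points. In that case $C_w$ is a plane conic, and it is smooth at its two points with $z = 0$. By Lemma 13, the singular locus of $X'$ does not dominate $R$. Generic smoothness then shows that, for general $w$, the rest of $C_w$ is smooth as well. This proves the claim.

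Let $R^0 \subset R$ be the open set where $\Delta \ne 0$, and let $\mathcal C \to R^0$ be the family of the conics $C_w$. The natural morphism $\mathcal C \to X'$ is birational.

Let $G$ be the variety of lines on $R$. It is a projective homogeneous variety under $\mathrm{SO}(Q_1|_E)$, and it has a $k$-point because the Witt index is at least 2. It is therefore $k$-rational. Define

$$W = \{(\Lambda,w,p) : \Lambda \in G,\ w \in \Lambda\cap R^0,\ p \in C_w\}.$$

This variety is smooth and geometrically integral, and $(\Lambda,w,p)\mapsto p$ is a morphism $W \to X$.

**Proposition 14.** *The variety $W$ is stably birational to $X'$, and it satisfies the Hasse principle and weak approximation. For every place $v$, it has a $k_v$-point whose image in $X$ lies in $\Omega_v$.*

*Proof.* The fibre of $W \to \mathcal C$ over $(w,p)$ is the variety of lines on $R$ through $w$. This is the smooth quadric attached to the form induced by $Q_1|_E$ on $w^\perp/\langle w\rangle$. By Witt cancellation, that form is isotropic over any field over which $w$ is defined. The generic fibre is therefore rational, and $W$ is stably birational to $X'$. By Lemma 13 and the stable birational invariance of the Brauer group, $\operatorname{Br}k \to \operatorname{Br}W^c$ is onto.

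We now check the assumptions of Lemma 7 for the projection $W \to G$. If the line $\Lambda$ meets $R^0$, the fibre over $\Lambda$ is a smooth conic bundle over $\Lambda\cap R^0$. Since $\deg\Delta = 4$, this open set omits at most four geometric points of $\Lambda$. The first assumption follows, and so does the second, by Theorem 5.

For the third assumption we take $\Gamma = C$. The locus $L_w = 0$ has codimension at least 2 in $R$. As $R$ is homogeneous, a general line $\Lambda$ avoids it. The equations $L_w = 0$, for $w \in \Lambda$, then describe a pencil of lines in the plane $\mathbb P(\Pi)$.

A general point $x \in C$ lies on exactly one of these lines, say the one indexed by $w(\Lambda,x) \in \Lambda$. The map $x \mapsto w(\Lambda,x)$ is not constant, since $C$ is not contained in a line. Hence $w(\Lambda,x) \in R^0$ for general $(\Lambda,x)$. Putting $z = 0$ in (4) shows that $x \in C_{w(\Lambda,x)}$. We obtain a rational map over $G$,

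$$\sigma: G\times C \dashrightarrow W, \qquad (\Lambda,x)\longmapsto\big(\Lambda,\ w(\Lambda,x),\ x\big).$$

By Lemma 7, the variety $W$ has (BM). As $\operatorname{Br} W^c$ consists of constant classes, $W$ satisfies the Hasse principle and weak approximation.

It remains to find the local points. For $v \in S$, the set $G(k_v)\times(C(k_v)\cap\Omega_v)$ is Zariski dense in $G\times C$, by Proposition 12(3). It thus contains a point at which $\sigma$ is defined, and the image of that point under $\sigma$ is as required.

For $v \notin S$, Lemma 11(2) gives a smooth $k_v$-point of $X'$. Then $X'(k_v)$ is Zariski dense in $X'$, so $\mathcal C$ has a $k_v$-point. This point lifts to $W$ by the first paragraph of the proof, and its image lies in $\Omega_v = X(k_v)$. □

## 5. The Main Result

**Theorem 15.** *Let $k$ be a number field, and let $X \subset \mathbb P^{n-1}_k$ be a smooth complete intersection of three quadrics in $n \ge 14$ variables. Then $X$ satisfies the Hasse principle and weak approximation.*

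*Proof.* Suppose that $X$ has points everywhere locally, and let open sets $\Omega_v$ be given as in Section 3. By Proposition 14, the variety $W$ has a $k$-point whose image in $X(k)$ lies in $\Omega_v$ for every $v \in S$. At the other places $\Omega_v = X(k_v)$, so there is no further condition. □

The assumption $n \ge 14$ is used in full at two essential points. The local construction in Proposition 10 needs a pencil in $n-3 \ge 11$ variables. The last application of Theorem 1 in Proposition 12 needs $n-6 \ge 8$.

With three more variables, the conditions at the finite places disappear.

**Corollary 16.** *A smooth complete intersection of three quadrics in at least $17$ variables over $k$ has a rational point if and only if it has a point at every real place.*

*Proof.* We recall the local argument from [14]. If $v$ is finite, $Q_1+tQ_2$ vanishes on a subspace of dimension 5 over $k_v(t)$. By Amer's theorem, $Q_1$ and $Q_2$ vanish on a common subspace of dimension 5 over $k_v$. The form $Q_3$ is isotropic on this subspace, so $X(k_v) \neq \emptyset$. Now apply Theorem 15. □

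Singular intersections can be treated at the cost of extra variables.

**Corollary 17.** *Let $X$ be defined by three quadratic forms in $n$ variables over $k$. Suppose that the points of $X$ where the three gradients are linearly dependent form a set of dimension $s \ge 0$. If $n \ge s+15$, then the complement $X^0$ of this set satisfies the Hasse principle and weak approximation.*

*Proof.* Let points $P_v \in X^0(k_v)$ be given for $v$ in a finite set $S$. We may assume that $S$ contains the archimedean places and those whose residue field has fewer than $216$ elements. At all other places, any three quadratic forms in at least 13 variables have a nontrivial common zero, by Heath-Brown [13].

For each $v \in S$, choose a linear subspace of codimension $s+1$ that meets $X^0$ transversally at $P_v$. By Bertini's theorem and weak approximation on the Grassmannian, there is a subspace over $k$ that is close to all of these and cuts out a smooth complete intersection contained in $X^0$. This section involves $n-s-1 \ge 14$ variables. It has points near $P_v$ for $v \in S$, by the implicit function theorem, and it has points at all other places. Theorem 15 applies to it. □

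**Some Examples.** Let $L = k(\theta)$ have degree $n \ge 17$, let $f$ be the minimal polynomial of $\theta$, and let $\delta \in L^\times$. Consider the three forms

$$x \longmapsto \operatorname{Tr}_{L/k}\big(\delta\,\theta^jx^2/f'(\theta)\big), \qquad j = 0,1,2.$$

Over $\overline k$ they become diagonal, and any three columns of their coefficient matrix are independent by Vandermonde's formula. They therefore span a smooth net. By Euler's formulas for these traces, $x$ is a common zero exactly when $\delta x^2 = g(\theta)$ for a polynomial $g$ of degree at most $n-4$.

Suppose that $f$ has at least four nonreal roots at every real place $v$ of $k$. By interpolation, there is a nonzero real polynomial $g$ of degree at most $n-4$ that agrees with $\delta$ at the real roots. Then $g(\theta)/\delta$ is a nonzero square in $L\otimes k_v$, so the three forms have a real zero.

By Corollary 16, every class in $L^\times/L^{\times2}$ is then represented by a polynomial in $\theta$ of degree at most $n-4$. For instance, every nonzero element of $\mathbb Q(\sqrt[17]{2})$ is a square times a rational polynomial of degree at most 13 in $\sqrt[17]{2}$.
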